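\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbf{Z}}\newcommand{\Q}{\mathbf{Q}}\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}\newcommand{\Sph}{\mathbf{S}}\newcommand{\TT}{\mathbf{T}}
\newcommand{\CP}{\mathbf{CP}^\infty}
\renewcommand{\O}{\mathcal{O}}\renewcommand{\H}{\mathcal{H}}\renewcommand{\L}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}\newcommand{\M}{\mathsf{M}}\newcommand{\G}{\mathcal{G}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\law}{\mathrm{law}}\newcommand{\act}{\mathrm{act}}
\newcommand{\Ell}{\mathrm{Ell}}\newcommand{\ori}{\mathrm{or}}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\TMF}{TMF}\DeclareMathOperator{\KU}{KU}
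\DeclareMathOperator{\Law}{Law}\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Lat}{Lat}\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theoremalph}{Theorem}\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}\newtheorem{mydef}[equation]{Definition}
\theoremstyle{remark}\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{On Abel's theorem for derived curves and\\ topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A classical pointed curve of genus one has exactly one group law. In spectral algebraic geometry the group law is imposed as extra structure, and this structure is part of Lurie's moduli description of $\TMF$. We prove that an orientation makes it redundant: over any $\E_\infty$-ring, an oriented pointed curve of genus one has a contractible space of strict group laws. Thus $\TMF$ is the ring of functions on the moduli stack of oriented curves of genus one. Without an orientation, existence and uniqueness of the group law hold after every base change precisely when no fibre is supersingular. Two applications follow. First, oriented elliptic curves over a $p$-complete complex-periodic ring $A$ are the same as flat $A$-algebras mapping to the Tate construction $A^{t\TT}$ whose $\pi_0$ is given by a Weierstrass equation. Second, oriented curves of higher genus exist only over $\Q$.
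\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Abel's theorem says that a smooth proper curve of genus one with a marked point is a commutative group scheme in exactly one way. It gives an identification of classical stacks
\begin{equation}\label{eq:abel}
\M_{\Ell}^\heartsuit\xrightarrow{\ \simeq\ }\M_{1,1}^\heartsuit ,
\end{equation}
and it is the reason that one can write down an elliptic curve by writing down a curve.

In this article we determine what becomes of (\ref{eq:abel}) over $\E_\infty$-rings. It fails, and it fails exactly along the supersingular locus (Theorem~\ref{thm:B}). For the curves which occur in elliptic cohomology, namely the oriented ones, it holds everywhere (Theorem~\ref{thm:A}). The group law can therefore be deleted from the moduli problem that defines topological modular forms (Corollary~\ref{cor:C}). The proof combines the deformation theory of group laws with a study of the double loop spaces of a curve, in which the ring of integer-valued polynomials appears.

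\subsection*{Background}

Lurie defines $\TMF$ as the global sections of the moduli stack $\M_\Ell^\ori$ of oriented elliptic curves \cite{survey,ec2}. A point of this stack with values in an $\E_\infty$-ring $A$ has three parts:
\begin{enumerate}
\item a flat $A$-scheme $C$ with a section $e$, whose underlying classical scheme is a smooth proper curve of genus one;
\item a \emph{strict} group law on $C$, that is, a lift of its functor of points to connective $\Z$-modules;
\item an orientation, which is a pointed map $S^2\to C(A)$ satisfying a nondegeneracy condition.
\end{enumerate}
The second part consists of infinitely many coherences, and they matter: they are the input to equivariant elliptic cohomology \cite{GM,GLP}.

Oriented elliptic curves are hard to construct. In their work on the derived Tate curve, Davies and Linskens \cite[\S1]{DL} name two obstacles. There is no way to define a derived curve by a Weierstrass equation, and a derived curve, once found, does not come with a group law. They get around both by building a $p$-divisible group from equivariant $K$-theory and applying the Serre--Tate theorem. Our aim is to remove the second obstacle in general and, over $p$-complete rings, to say what replaces the Weierstrass equation.

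\subsection*{Main result}

The definition of an orientation does not mention the group law. It asks that the map $S^2\to C(A)$ identify the loop scheme of $C$ at $e$ with $\Spec A^{S^1}$; see Definition~\ref{df:or}. It thus makes sense for any pointed curve.

\begin{theoremalph}\label{thm:A}
Let $A$ be an $\E_\infty$-ring and let $(C,e)$ be a pointed curve of genus one over $A$ which admits an orientation. Then the space of strict group laws on $C$ with unit $e$ is contractible.
\end{theoremalph}

There are no hypotheses on $A$: it need not be even, Noetherian, complete or complex-orientable. The next theorem shows where the orientation is needed.

\begin{theoremalph}\label{thm:B}
Let $(C,e)$ be a pointed curve of genus one over a connective $\E_\infty$-ring $R$. The following are equivalent.
\begin{enumerate}
\item For every connective $R$-algebra $B$, the space of strict group laws on $C_B$ with unit $e$ is contractible.
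\item No geometric fibre of $C$ is supersingular.
\end{enumerate}
\end{theoremalph}

Near the supersingular locus the argument for Theorem~\ref{thm:A} runs as follows. The orientation is a class in $\pi_2$ of the space of points of $C$, based at $e$. We show that it spreads out uniquely to a class in $\pi_2\Aut(C)$, and that $\Aut(C)$ has no higher homotopy. So $\CP$ acts on $C$, and with it the Quillen formal group of $A$. An action of a formal group is a structure that can be followed up the Postnikov tower of $\tau_{\geq0}A$, which an orientation is not. At each stage of the tower it determines the group law, because a supersingular curve has no infinitesimal cohomology.

\subsection*{Applications}

\subsubsection*{Topological modular forms without group laws}

Write $\M_{1,1}^\ori(A)$ for the space of pointed curves of genus one over $A$ together with an orientation.

\begin{coralph}\label{cor:C}
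The forgetful map $\M_\Ell^\ori\to\M_{1,1}^\ori$ is an equivalence. In particular $\TMF\simeq\Gamma(\M_{1,1}^\ori,\O)$, and an oriented curve of genus one over $A$ makes $A$ a complex-periodic $\E_\infty$-$\TMF$-algebra. If $A$ is complex-periodic and the height of its formal group is bounded uniformly over all primes, then
\[\Map_{\CAlg}(\TMF,A)\simeq\M_{1,1}^\ori(A).\]
\end{coralph}

In the equivariant elliptic cohomology of \cite{GM}, the curve is the value of the theory on the circle group $\TT$, and the group law is what produces the values on all other compact Lie groups. So the oriented scheme attached to $\TT$ already determines the whole global $\E_\infty$-ring of \cite[Th.D]{GLP}.

\subsubsection*{Weierstrass equations}

Let $A$ be complex-periodic, so that $\pi_0A^{h\TT}$ and $\pi_0A^{t\TT}$ are, locally on $A$, rings of power series and of Laurent series. A \emph{Weierstrass algebra} over $A$ is a flat $\E_\infty$-$A$-algebra $J$ together with an $A$-algebra map $J\to A^{t\TT}$ having the following property. For some elliptic curve $E$ over $\pi_0A$ and some isomorphism of pointed formal schemes $\Spf\pi_0A^{h\TT}\cong\widehat E$, the map $\pi_0J\to\pi_0A^{t\TT}$ is the Laurent expansion of functions on $E\smallsetminus e$. Locally this says that $\pi_0J$ is generated by two Laurent series with poles of order $2$ and $3$ which satisfy a smooth Weierstrass equation.

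\begin{coralph}\label{cor:D}
Let $A$ be $p$-complete and complex-periodic. The following spaces are equivalent:
\begin{enumerate}
\item oriented elliptic curves over $A$;
\item pointed curves $C$ of genus one over $A$ with an equivalence of pointed formal schemes $\Spf A^{\CP}\simeq\widehat C$;
\item Weierstrass algebras over $A$.
\end{enumerate}
\end{coralph}

Neither (2) nor (3) asks for compatibility with any group structure, not even on $\pi_0$. The compatibility is forced by the $\E_\infty$-structure.

\subsubsection*{Curves of higher genus}

Once the group law is gone, one can ask for cohomology theories attached in the same way to curves of any genus. For genus at least two there are only rational ones.

\begin{theoremalph}\label{thm:E}
If a pointed curve of genus $g\geq2$ over an $\E_\infty$-ring $A$ admits an orientation, then $A$ is a $\Q$-algebra.
\end{theoremalph}

\subsection*{Outline}

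In \S\ref{sec:defs} we fix definitions and show that group laws on a curve are classified by an $\E_\infty$-ring. In \S\ref{sec:def} we compare the deformations of a group law with the deformations of the curve, possibly carrying an action of a formal group. The comparison is computed over a field in \S\ref{sec:field}, which proves Theorem~\ref{thm:B}. Orientations enter in \S\ref{sec:loops}, where we study double loop spaces and prove Theorem~\ref{thm:E}. Theorem~\ref{thm:A} is proved in \S\ref{sec:proof}, and Corollaries~\ref{cor:C} and~\ref{cor:D} in \S\ref{sec:app}.

\subsection*{Previous and future work}

Strict elliptic curves, orientations and their moduli are due to Lurie \cite{ec1,ec2}, and the characteristic zero case of Theorem~\ref{thm:B} is surely known to experts. Recent work on isogenies and rigidity \cite{GN}, and on the passage between group objects and equivariant cohomology theories \cite{LMN,BK}, takes the group law as given. We know of no earlier statement of Theorem~\ref{thm:A}.

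Several ingredients are borrowed. The appearance of integer-valued polynomials in the bar construction on the cochains of a circle goes back to To\"en \cite{toen}; spherical forms of this ring are studied in \cite{antieau,HM}. Proposition~\ref{pr:field}(2) is a case of Ogus's description of infinitesimal cohomology as the part on which Frobenius is bijective \cite{ogus}. The failure of Abel's theorem at supersingular points comes from higher Ext groups of the kind found by Breen \cite{breen}. Theorem~\ref{thm:E} is in the spirit of the obstructions to spherical lifts found by Brantner and Taelman \cite{BT}, although the argument is different.

We treat only smooth curves. Our method uses smoothness at every point, and we make no claim about nodal or cuspidal cubics, hence none about $\mathrm{Tmf}$ or $\mathrm{tmf}$.

\subsection*{Notation}

We use the language of \cite{ha,sag}. Mapping spaces are written $\Map$ and mapping spectra $\map$. A \emph{presheaf} over a connective $\E_\infty$-ring $R$ is a functor on connective $R$-algebras, and schemes and formal schemes are identified with their functors of points. The presheaf $B\mapsto B$ is written $\O$. For a presheaf of spaces $X$ we put $\Gamma(X,\O)=\lim_{\Spec B\to X}B$, and $\widetilde\Gamma$ denotes the reduced version. The classical scheme underlying $X$ is $X^\heartsuit$.

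A connective $\Z$-module is a product-preserving functor from $\Lat^{\mathrm{op}}$ to spaces, where $\Lat$ is the category of finitely generated free abelian groups. Writing natural transformations as an end, we obtain the following for presheaves $X,Y$ of connective $\Z$-modules:
\begin{equation}\label{eq:end}
\Map_\Z(X,Y)\text{ is naturally a limit of finite powers of the spaces }\Map(X^a,Y).
\end{equation}
The same holds for maps of monoids.

Completeness with respect to a finitely generated ideal $I$ is meant in the derived sense. We use the following facts from \cite[\S7.3]{sag}. A module is $I$-complete if and only if its homotopy groups are. The completion of a connective module is connective and has the same $\pi_0/I$. An $I$-complete discrete ring is Henselian along $I$.

\section{Group laws and orientations}\label{sec:defs}

\begin{mydef}
Let $R$ be a connective $\E_\infty$-ring. A \emph{curve of genus $g$} over $R$ is a flat spectral algebraic space $f\colon C\to\Spec R$ such that $C^\heartsuit$ is smooth and proper over $\pi_0R$, with geometric fibres connected curves of genus $g$. It is \emph{pointed} if it is equipped with a section $e$, in which case it is a scheme. A \emph{group law} on a pointed curve of genus one is a lift of the pointed presheaf $C$ to connective $\Z$-modules. We write $\Law(C)$ for the space of group laws.

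Over an arbitrary $\E_\infty$-ring $A$, these notions refer to $R=\tau_{\geq0}A$, and $C(A)$ means $C(R)$. We write $C_A$ for the base change of $C$ to $A$.
\end{mydef}

Curves are varieties in the sense of \cite[\S1.1]{ec1}, and a pointed curve of genus one with a group law is a strict elliptic curve in the sense of \cite[\S1.5]{ec1}. Let $\M_{1,1}$ and $\M_\Ell$ be the functors sending a connective $\E_\infty$-ring to its space of pointed curves of genus one and of strict elliptic curves. Then $\Law(C)$ is the fibre of $\M_\Ell(R)\to\M_{1,1}(R)$ over $C$.

We use two results of Lurie. The functor of proper flat spectral algebraic spaces, locally almost of finite presentation, is cohesive and nilcomplete and has a cotangent complex \cite[\S19.4]{sag}. A functor with these three properties which agrees with a Deligne--Mumford stack on discrete rings is a spectral Deligne--Mumford stack \cite[Th.18.1.0.2]{sag}.

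\begin{prop}\label{pr:classifier}
For a pointed curve $C$ of genus one over a connective ring $R$, the functor $B\mapsto\Law(C_B)$ on connective $R$-algebras is corepresented by a connective $R$-algebra $\G_C$.
\end{prop}

\begin{proof}
The functor $\M_\Ell$ is a spectral Deligne--Mumford stack by \cite[Th.2.4.1]{ec1}. The functor $\M_{1,1}$ is the universal curve over an open subfunctor of the functor of proper flat algebraic spaces. So it is cohesive and nilcomplete and has a cotangent complex, and it too is a spectral Deligne--Mumford stack. By the classical theorem \cite[Ths.2.1.2 \& 2.5.1]{km}, the map $\M_\Ell\to\M_{1,1}$ is an isomorphism on underlying classical stacks. It is therefore affine.
\end{proof}

Let $\Delta$ be the diagonal of a pointed curve $C$. The fibre of $\O\to\Delta_*\O$ is a line bundle on $C\times C$, since it is flat over $R$ and its $\pi_0$ is a line bundle. Its pullback along $\Delta$ is a line bundle $\omega$ on $C$ lifting $\Omega^1_{C^\heartsuit}$. The algebra
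\[\K=\Delta^*\Delta_*\O\]
of functions on the free loop space of $C$ is augmented by the constant loops, and its augmentation ideal is $\Sigma\omega$. For $x\in C(B)$ we have
\begin{equation}\label{eq:loops}
\Omega_xC(B)=\Map_{\CAlg_B}(x^*\K,B),\qquad
\Omega^2_xC(B)=\Map_{\CAlg_B}(x^*(\O\otimes_\K\O),B).
\end{equation}

\begin{mydef}\label{df:or}
Let $C$ be a pointed curve over $A$ and put $R=\tau_{\geq0}A$. A pointed map $\eta\colon S^2\to C(R)$ determines a map of augmented algebras
\[e^*\K\otimes_RA\longrightarrow A^{S^1}.\]
We call $\eta$ an \emph{orientation} if this map is an equivalence.
\end{mydef}

On augmentation ideals this is the suspension of Lurie's Bott map $e^*\omega\otimes_RA\to\Sigma^{-2}A$; see \cite[\S4.2]{ec2}. So if $C$ has a group law, Definition~\ref{df:or} is the definition of \cite[\S7.2]{ec2}. Orientations are stable under base change. If one exists then $\Sigma^{-2}A$ is projective of rank one, so $A$ is weakly $2$-periodic.

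\section{Deforming group laws}\label{sec:def}

Fix a connective ring $R$, and let $G$ be either zero or a one-dimensional formal group over $R$. For a connective $R$-algebra $B$ we consider two spaces:
\begin{itemize}
\item $\M^\law(B)$, the space of strict elliptic curves $E$ over $B$ with a $\Z$-linear map $\phi\colon G_B\to E$;
\item $\M^\act(B)$, the space of pointed curves $C$ of genus one over $B$ with an action of $G_B$ on $C$. The action need not fix $e$.
\end{itemize}
Letting $G$ act by translations defines a map $u\colon\M^\law\to\M^\act$. When $G=0$ this is the map $\M_\Ell\to\M_{1,1}$.

\begin{lemma}\label{lm:cohesive}
Both functors are cohesive and nilcomplete, and $u$ is an equivalence on discrete rings.
\end{lemma}

\begin{proof}
Let $\mathsf V$ be the functor of unpointed curves of genus one. It is cohesive and nilcomplete, as are $\M_{1,1}$, $\M_\Ell$ and the functor of points of any curve. An action of $G_B$ on $C$ is a map $\mathrm BG\times\Spec B\to\mathsf V$ sending the base point to $C$, where $\mathrm BG$ is the classifying presheaf. The space of all maps $\mathrm BG\times\Spec B\to\mathsf V$ is the limit of the spaces $\mathsf V(T\otimes_RB)$ over the points $\Spec T\to\mathrm BG$. Similarly, by (\ref{eq:end}), $\Map_\Z(G_B,E)$ is a limit of spaces $E(T\otimes_RB)$. Tensoring with a connective $T$ preserves pullbacks along maps which are surjective on $\pi_0$, and it preserves the connectivity of maps. The first claim follows.

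If $B$ is discrete, then $C$ and $G_B^a\times C$ are classical (formal) schemes, so both spaces are the classical groupoids. Give $C$ its group law. A point $g$ of $G$ acts by $x\mapsto\alpha_g(x)+\phi(g)$, where $\alpha_g$ is an automorphism of the elliptic curve. As $\alpha_g$ is the identity modulo nilpotents, it is the identity by rigidity \cite[Th.2.4.2]{km}. Hence the action is translation by a unique homomorphism $\phi$.
\end{proof}

Put $S=\pi_0R$ and fix $\xi=(E,\phi)\in\M^\law(S)$. Let $D$ be the cofibre of $\phi$ in presheaves of $\Z$-modules over $S$. As a presheaf of spaces, $D$ is the homotopy quotient of $E$ by $G_S$. For a connective $S$-module $M$, define a presheaf of $\Z$-modules by
\[\ee_M(B)=\fib\big(E(B\oplus B\otimes_SM)\to E(B)\big)=\Map_S(L_e,B\otimes_SM).\]
Here $L_e$ is the fibre at $e$ of the $\E_\infty$-cotangent complex of $E$. Everything depends on the forgetful map
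\[\rho_M\colon\Map_\Z(D,\ee_M)\longrightarrow\Map_*(D,\ee_M).\]
For an $R$-algebra $B$ with a map to $S$, write $F^\law(B)$ and $F^\act(B)$ for the fibres of $\M^\law(B)$ and $\M^\act(B)$ over $\xi$.

\begin{prop}\label{pr:postnikov}
\begin{enumerate}
\item The map $F^\law(S\oplus M)\to F^\act(S\oplus M)$ is equivalent to $\rho_{\Sigma M}$.
\item If $\rho_{\Sigma^j\pi_nR}$ is an equivalence for all $j,n\geq1$, then $F^\law(R)\to F^\act(R)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be either functor. By cohesiveness $F(S\oplus M)\simeq\Omega F(S\oplus\Sigma M)$. This is the space of automorphisms of the trivial deformation of $\xi$ to $S'=S\oplus\Sigma M$ which restrict to the identity over $S$. Any endomorphism restricting to the identity is an automorphism, by flatness.

Base change of presheaves along $S\to S'$ has a right adjoint, given by precomposition with $B\mapsto B\otimes_SS'$. It takes $E_{S'}$ to the presheaf $B\mapsto E(B\oplus B\otimes_S\Sigma M)$, which splits as a presheaf of $\Z$-modules as $E\times\ee_{\Sigma M}$. The unit of the adjunction is the inclusion of the first factor. So the automorphisms in question are the sections of the projection $E\times\ee_{\Sigma M}\to E$ which respect the relevant structure, where $G$ maps to, and acts on, the first factor.

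For $F^\law$ these are the $\Z$-linear maps $E\to\ee_{\Sigma M}$ with a nullhomotopy on $G$, so they form $\Map_\Z(D,\ee_{\Sigma M})$. For $F^\act$ they are the pointed $G$-invariant maps $E\to\ee_{\Sigma M}$, so they form $\Map_*(D,\ee_{\Sigma M})$. This proves (1).

By \cite[Cor.7.4.1.28]{ha}, $\tau_{\leq n}R$ is the pullback of $\tau_{\leq n-1}R\to S\oplus\Sigma^{n+1}\pi_nR\leftarrow S$. Hence $F(\tau_{\leq n}R)$ is the fibre of $F(\tau_{\leq n-1}R)\to F(S\oplus\Sigma^{n+1}\pi_nR)$. Part (2) follows from (1), induction and nilcompleteness.
\end{proof}

We need two cases: $G=0$, so that $D=E$, and $\phi$ an isomorphism onto the formal completion $\widehat E$, so that $D=E/\widehat E$.

\begin{lemma}\label{lm:obstruction}
Let $E$ be an elliptic curve over a discrete ring $S$, and let $D$ be $E$ or $E/\widehat E$. There is a connective $S$-module $N(D)$, compatible with base change of discrete rings, such that $\fib(\rho_M)\simeq\Map_S(N(D),M)$ naturally in $M$. The maps $\rho_{\Sigma^jM}$ are equivalences for all $j\geq0$ if and only if $\map_S(N(D),M)=0$.
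\end{lemma}

\begin{proof}
Let $\mathcal C$ be the coalgebra of distributions on $\widehat E$, a projective $S$-module. Then
\[\Map(E^a\times\widehat E^b,\ee_M)\simeq\Map_S\big(L_e\otimes_S\Gamma(E^a,\O)^\vee\otimes_S\mathcal C^{\otimes b},\,M\big).\]
The module on the right is connective and compatible with base change. Each $D^a$ is a colimit of presheaves $E^a\times\widehat E^b$. So by (\ref{eq:end}) the source and target of $\rho_M$ are limits of such functors of $M$. They are therefore corepresented by connective modules $N_\Z$ and $N_*$, compatible with base change. Take $N(D)$ to be the cofibre of the map $N_*\to N_\Z$ which induces $\rho$.
\end{proof}

\section{Abel's theorem away from the supersingular locus}\label{sec:field}

\begin{prop}\label{pr:field}
Let $E$ be an elliptic curve over an algebraically closed field $k$.
\begin{enumerate}
\item If $k$ has characteristic zero or $E$ is ordinary, then $N(E)=0$.
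\item If $E$ is supersingular, then $N(E/\widehat E)=0$.
\item If $E$ is supersingular, then $N(E)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
We must decide whether the maps $\rho_{\Sigma^jk}$ are equivalences. Unadorned tensor products and mapping spectra are taken over $\Sph$.

The group law makes the functor $\Map_k(L_e,-)$ take values in $\Z$-modules, so $L_e$ is a module over $\Z\otimes k$. As a presheaf of $\Z$-modules, $\ee_{\Sigma^jk}$ is the connective cover of $\Sigma^j\map_k(L_e,\O)$. For any presheaf of $\Z$-modules $X$ and any $(\Z\otimes k)$-module $L$ we have
\begin{equation}\label{eq:strip}
\map_\Z(X,\map_k(L,\O))\simeq\map_{\Z\otimes k}(L,\map(X,\O)).
\end{equation}
Pointed maps out of $E$ are $\Z$-linear maps out of $\Z\otimes\Sigma^\infty E$. So the counit $\Z\otimes\Sigma^\infty E\to E$ induces a map of $(\Z\otimes k)$-modules
\[\Psi\colon\map(E,\O)\longrightarrow\map(\Z\otimes\Sigma^\infty E,\O)=\map(\Z,\widetilde\Gamma(E,\O)),\]
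and $N(E)=0$ if and only if $\map_{\Z\otimes k}(L_e,\Psi)$ is an equivalence. Note that $\widetilde\Gamma(E,\O)\simeq\Sigma^{-1}k$. We will also use that a presheaf of connective spectra $X$ is the colimit of the $\Sigma^{-n}\Sigma^\infty\mathrm B^nX$, where $\mathrm B^n$ is the iterated bar construction. This gives
\begin{equation}\label{eq:deloop}
\map(X,\O)\simeq\lim_n\Sigma^n\widetilde\Gamma(\mathrm B^nX,\O).
\end{equation}

\emph{Characteristic zero.} The functor $\Gamma(-,\O)^\vee$ is symmetric monoidal on powers of $E$. So $\Gamma(E,\O)^\vee$ is an $\E_\infty$-$k$-algebra, and $\Gamma(\mathrm B^nE,\O)$ is dual to its $n$-fold bar construction. This algebra has homotopy $k\oplus\Sigma k$, so it is free on a class of degree $1$, and its $n$-fold bar construction is free on the suspended class of degree $n+1$. By (\ref{eq:deloop}), $\map(E,\O)\to\widetilde\Gamma(E,\O)$ is an equivalence. This map is $\Psi$, as $\Z\otimes k=k$.

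\emph{The ordinary case.} Let $p$ be the characteristic. First, $\map(\mu_p,\O)=0$. Indeed, $\widetilde\Gamma((\mathrm B\mu_p)^a,\O)=0$ because $\mu_p^a$ is linearly reductive. For $n\geq1$ the presheaf $\mathrm B^n\mu_p$ is the realisation of a multisimplicial presheaf with terms $(\mathrm B\mu_p)^a$, so (\ref{eq:deloop}) applies.

Let $P\cong\Q_p/\Z_p$ be the group of $p$-power torsion points of $E(k)$, regarded as a constant presheaf, and let $X$ be the cofibre of $P\to E$. Multiplication by $p$ on $E$ is a finite flat cover with kernel $\mu_p\times\Z/p$. So the cofibre of $p$ on $X$ has the same flat sheafification as $\Sigma\mu_p$. Since $\O$ is a flat sheaf, $p$ is invertible on $\map(X,\O)$. This is a $k$-module, so it vanishes. Therefore
\[\map(E,\O)\simeq\map(P,k)\simeq\map(\Sigma\Z,k)\]
as $(\Z\otimes k)$-modules. The target of $\Psi$ is also $\map(\Sigma\Z,k)$. This module is coinduced from the $k$-module $\Sigma^{-1}k$, so up to homotopy its endomorphisms are the scalars, and they are detected on $\pi_{-1}$.

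It remains to see that $\Psi$ is nonzero on $\pi_{-1}$, where it is the forgetful map $\pi_{-1}\map(E,\O)\to H^1(E,\O)$. The Verschiebung $E^{(p)}\to E$ is an \'etale isogeny with kernel $\Z/p$. It gives a map of \'etale sheaves of spectra $E\to\Sigma\Z/p\to\Sigma\O$. Its class in $H^1(E,\O)$ is the image of the class of a connected cover under $H^1_{\text{\'et}}(E,\Z/p)\to H^1(E,\O)$, and this map is injective by Artin--Schreier theory. So $\Psi$ is an equivalence, and (1) is proved.

\emph{The supersingular case.} Let $D=E/\widehat E$ and let $E_n$ be the kernel of the $n$-fold Frobenius $E\to E^{(p^n)}$. We have $\Gamma(\widehat E^b\times E^a,\O)=\lim_n\Gamma(E_n^b\times E^a,\O)$. Apply this to the bar construction computing $D^a$ and use flat descent. We obtain
\[\Gamma(D^a,\O)\simeq\lim_n\Gamma\big((E^{(p^n)})^a,\O\big),\]
with transition maps given by Frobenius. These vanish on $H^1$, hence on all cohomology in positive degrees. So $\widetilde\Gamma(D^a,\O)=0$ for all $a$. By (\ref{eq:end}), the source and target of $\rho_{\Sigma^jk}$ are then both contractible. This proves (2).

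For (3), suppose that $N(E)=0$, so that $\map_{\Z\otimes k}(L_e,\fib\Psi)=0$. The source and target of $\Psi$ are coconnective: for the source, combine (\ref{eq:strip}) for $L=\Z\otimes k$ with (\ref{eq:end}). Also $L_e$ is connective with $\pi_0L_e=k$. So the top homotopy group of $\fib\Psi$ would survive to the mapping spectrum, and we conclude that $\Psi$ is an equivalence. Taking $L=k$ in (\ref{eq:strip}) gives $\map_\Z(E,\O)\simeq\widetilde\Gamma(E,\O)$, which is bounded. The same holds for $E^{(p)}$, a base change of $E$ along an automorphism of $k$. The exact sequence of flat sheaves $\alpha_p\to E\to E^{(p)}$ then shows that $\map_\Z(\alpha_p,\O)$ is bounded.

On the other hand, $\map_\Z(\alpha_p,\O)$ is the spectrum of natural transformations, between functors from $\Lat$ to $\Z$-modules, from $\Lambda\mapsto\Lambda$ to $\Lambda\mapsto\Gamma(\underline{\Hom}(\Lambda,\alpha_p),\O)$. The second functor is the truncated symmetric algebra on $\Lambda\otimes_\Z k$, which has $\Lambda\otimes_\Z\F_p$ as a direct summand. So $\pi_{-i}\map_\Z(\alpha_p,\O)$ contains the Mac Lane cohomology group $\mathrm{HML}^i(\Z,\F_p)$. This group is nonzero whenever $i\geq0$ is a multiple of $2p$, by \cite{FP}. We have reached a contradiction.
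\end{proof}

Fix a prime $p$. Let $U=\Z_{(p)}[a_1,a_2,a_3,a_4,a_6,\Delta^{-1}]$ be the universal $p$-local ring with a smooth Weierstrass equation, and let $v\in U$ be a lift of the Hasse invariant. We also write $v$ for its image in any $U$-algebra.

\begin{cor}\label{cor:support}
Let $E$ be an elliptic curve over a $\Z_{(p)}$-algebra $S$, given by a Weierstrass equation, and let $I=(p,v)$.
\begin{enumerate}
\item If $I=S$, then $N(E)=0$.
\item If $M$ is $I$-complete, then $\map_S(N(E/\widehat E),M)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
A complex over a Noetherian ring vanishes if its fibres at all primes do \cite[Lm.2.12]{neeman}. So for $S=U$, Proposition~\ref{pr:field} shows that $N(E)[1/p]$, $N(E)[1/v]$ and the Koszul quotient $N(E/\widehat E)/(p,v)$ all vanish. The same follows for any $S$ by base change, and both claims follow from this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
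Assume (2). We must show that $R\to\G_C$ is an equivalence. This can be checked Zariski locally and after localising at each prime $p$. So assume that $R$ is $p$-local and that $C^\heartsuit$ has a Weierstrass equation; then $(p,v)$ is the unit ideal. For any connective $R$-algebra $B$, apply Corollary~\ref{cor:support}(1), Lemma~\ref{lm:obstruction} and Proposition~\ref{pr:postnikov}(2) over $B$, with $G=0$. They show that the fibre $\Law(C_B)$ of $u$ is contractible.

Conversely, let $E$ be a supersingular geometric fibre over $k$, and let $B=k\oplus\Sigma^jk$. By Proposition~\ref{pr:postnikov}(1) and Lemma~\ref{lm:obstruction}, $\Law(E_B)\simeq\Map_k(N(E),\Sigma^{j+1}k)$. For large $j$ this is not contractible, by Proposition~\ref{pr:field}(3).
\end{proof}

\section{Double loops on an oriented curve}\label{sec:loops}

In this section $C$ is a pointed curve of genus $g\geq1$ over $A$ with an orientation $\eta$, and $R=\tau_{\geq0}A$. We study the quasi-coherent algebra
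\[\H=(\O\otimes_\K\O)\otimes_RA\]
on $C_A$, which by (\ref{eq:loops}) controls the double loop spaces of $C$.

The skeleta of the bar construction give $\H$ an exhaustive multiplicative filtration $\O=F_0\to F_1\to\cdots$. Its quotients are
\[F_n/F_{n-1}\simeq\L^{\otimes n},\qquad\L=\Sigma^2\omega\otimes_RA,\]
and the augmentation splits $F_1$ as $\O\oplus\L$. The orientation identifies $\L$ with $(\omega\otimes f^*e^*\omega^{-1})\otimes_RA$. So $\L$ is a line bundle on $C_A$ of fibrewise degree $2g-2$, and $\pi_0\L$ is trivial if $g=1$.

The orientation tells us what $\H$ is at the marked point. Let $\Int\subseteq\Q[x]$ be the ring of integer-valued polynomials, filtered by degree.

\begin{lemma}\label{lm:int}
Each $e^*F_n$ is a free $A$-module, and each map $e^*F_{n-1}\to e^*F_n$ is split injective. There is an isomorphism of filtered rings $\pi_0e^*\H\cong\pi_0A\otimes_\Z\Int$, under which $e^*\L$ is spanned by $x$.
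\end{lemma}

\begin{proof}
The orientation identifies $e^*\H$, with its filtration, with the base change to $A$ of $\Sph\otimes_{\Sph^{S^1}}\Sph$. The filtration quotients of the latter are copies of $\Sph$, and the attaching maps are null since $\pi_{-1}\Sph=0$. This gives the first statement.

The ring $\pi_0(\Sph\otimes_{\Sph^{S^1}}\Sph)$ has associated graded $\mathrm{Tor}^{H^*(S^1)}(\Z,\Z)$, the divided power algebra on a class $x$ of filtration $1$. The Eilenberg--Moore map to $H^0(\Omega S^1)$, the ring of functions $\Z\to\Z$, sends $x$ to the identity function up to sign. So it sends filtration $n$ into $\Int_{\leq n}$, and on associated graded groups it sends the $n$th divided power to $\pm x^n/n!$. This generates $\Int_{\leq n}/\Int_{\leq n-1}$, so the map is a filtered isomorphism onto $\Int$.
\end{proof}

By Lucas's theorem, $\Int_{<p^m}/p$ is the ring of functions $\Z/p^m\to\F_p$. Thus $\Int/p$ is an increasing union of finite \'etale $\F_p$-algebras. The next lemma lets us spread such information from $e$ to the whole curve.

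\begin{lemma}\label{lm:spread}
Let $\mathcal W$ be a vector bundle on $C^\heartsuit$ which is an iterated extension of line bundles of fibrewise degree $\leq0$, and let $M$ be a $\pi_0A$-module. A section of $\mathcal W\otimes M$ which vanishes along $e$ is zero. If all the degrees are negative, then every section is zero.
\end{lemma}

\begin{proof}
The derived global sections of a line bundle of negative degree form a projective $\pi_0A$-module in cohomological degree $1$. So such a line bundle has no sections after tensoring with $M$. This proves the second claim, and the first follows by applying it to $\mathcal W(-e)$.
\end{proof}

\begin{prop}\label{pr:flat}
Each $F_n$ is locally free, and there are exact sequences of vector bundles $0\to\pi_0F_{n-1}\to\pi_0F_n\to\pi_0\L^{\otimes n}\to0$ on $C^\heartsuit$. In particular $\H$ is flat.
\end{prop}

\begin{proof}
Assume this for indices less than $n$. The attaching map $\L^{\otimes n}\to\Sigma F_{n-1}$ gives a global section of
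\[\pi_{-1}(F_{n-1}\otimes\L^{\otimes-n})=\pi_0(F_{n-1}\otimes\L^{\otimes-n})\otimes_{\pi_0A}\pi_{-1}A.\]
The vector bundle here is an extension of negative powers of $\pi_0\L$, which have degree $\leq0$. The section vanishes along $e$ by Lemma~\ref{lm:int}, so it is zero by Lemma~\ref{lm:spread}. Hence the attaching map is null on every affine open.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $p$ be a prime, and consider the multiplication $\mu\colon\pi_0\L^{\otimes p}\to\pi_0F_p$ modulo $p$. Its projection to $\pi_0\L^{\otimes p}$ is a function on the curve over $\pi_0A/p$. This function is constant, and its value at $e$ is $p!=0$. So $\mu$ is a section of $\pi_0(F_{p-1}\otimes\L^{\otimes-p})\otimes\pi_0A/p$. As $g\geq2$, this bundle is an extension of line bundles of negative degree, so $\mu=0$.

At $e$, however, $\mu$ sends a generator to $x^p$, and $x^p\equiv x$ modulo $p\Int_{\leq p}$. Since $x$ is part of a basis of $\Int_{\leq p}$, we conclude that $\pi_0A/p=0$. This holds for every $p$.
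\end{proof}

Call a vector bundle \emph{unipotent} if it is an iterated extension of copies of $\O$. If $g=1$, then $\pi_0F_n$ and $\pi_0F_n/\pi_0F_{n'}$ are unipotent, as are their duals and tensor products.

\begin{prop}\label{pr:etale}
Suppose that $g=1$. Then $W_m=\pi_0F_{p^m-1}/p$ is a subalgebra of $\pi_0\H/p$, and it is finite \'etale over the reduction of $C^\heartsuit$ modulo $p$. On a supersingular geometric fibre, the cover $\Spec W_m$ splits completely.
\end{prop}

\begin{proof}
For large $n$, multiplication gives a map $W_m\otimes W_m\to(\pi_0F_n/p)/W_m$ of unipotent bundles. It vanishes along $e$, so it is zero by Lemma~\ref{lm:spread}, and $W_m$ is a subalgebra. As $\det W_m$ is trivial, the discriminant of $W_m$ is a function on the curve. So it is constant, and it is a unit because $W_m$ is \'etale at $e$.

Let $E$ be a supersingular geometric fibre, and let $E'\to E$ be a connected component of $\Spec W_m$ over $E$. After choosing an origin it is an \'etale isogeny. Its degree is prime to $p$, since $E'$ has no points of order $p$. So the direct image of $\O_{E'}$ is the sum of the line bundles attached to the characters of the kernel, and these are summands of $W_m|_E$. The line bundle of a nontrivial character is nontrivial of degree zero. It has no nonzero map to $\O$, and hence none to a unipotent bundle. So the kernel is trivial.
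\end{proof}

To use this we must lift maps from $\pi_0$ modulo $p$ to $\E_\infty$-rings.

\begin{lemma}\label{lm:lift}
Let $B$ be a connective $I$-complete $\E_\infty$-ring, and let $H$ be a flat $B$-algebra. Suppose that $\pi_0H/I$ is a sequential colimit of finite \'etale $\pi_0B/I$-algebras. Then
\[\Map_{\CAlg_B}(H,B)\simeq\Hom_{\pi_0B/I}(\pi_0H/I,\pi_0B/I).\]
\end{lemma}

\begin{proof}
The rings $\pi_0B$ and $\pi_0H^\wedge_I$ are Henselian along $I$. By this and \cite[Th.7.5.0.6]{ha}, the given finite \'etale algebras lift to a sequence of finite \'etale $B$-algebras $B_m$, with compatible maps to $H^\wedge_I$. The map $\colim B_m\to H^\wedge_I$ has connective source and target, and it becomes an equivalence after applying $-\otimes_B\pi_0B/I$. So it is an equivalence after $I$-completion, by Nakayama's lemma. Hence $\Map(H,B)\simeq\lim\Map(B_m,B)$, and $\Map(B_m,B)$ is the set of maps $\pi_0B_m/I\to\pi_0B/I$.
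\end{proof}

\begin{prop}\label{pr:double}
Suppose that $A$ is $I$-complete, where $I$ is a finitely generated ideal containing $p$.
\begin{enumerate}
\item The space $\Omega^2_eC(R)$ is discrete.
\item If $g=1$ and every geometric fibre of $C^\heartsuit$ over $\pi_0A/I$ is supersingular, then evaluation at $e$ is an equivalence
\[\Omega^2_\id\Map_R(C,C)\xrightarrow{\ \simeq\ }\Omega^2_eC(R).\]
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{pr:flat}, $\H'=\tau_{\geq0}\H$ is a flat algebra on $C$ with $\H'\otimes_RA\simeq\H$. The algebras $\H'$ and $\O\otimes_\K\O$ are connective and have the same base change to $A$. So they have the same maps to $\O_C=\tau_{\geq0}\O_{C_A}$, and likewise after pulling back along $e$. By (\ref{eq:loops}), the map in (2) is the restriction map between spaces of algebra maps
\[\Map(\H',\O_C)\longrightarrow\Map(e^*\H',R).\]
Part (1) now follows from Lemmas~\ref{lm:int} and~\ref{lm:lift}.

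For (2), note first that $\O_C$ is an $I$-complete object of $\QCoh(C)$. Indeed, $\QCoh(C)$ is generated by perfect complexes \cite[Pr.9.6.1.1]{sag}. The maps from a perfect complex to $\O_C$ form a perfect $R$-module \cite[Th.6.1.3.2]{sag}, which is $I$-complete. Choose a finite affine cover of $C$, and let $V$ range over its finite intersections. Then $\O_C$ is the limit of the direct images of the algebras $\O(V)^\wedge_I$, so
\[\Map(\H',\O_C)\simeq\lim_V\Map_{\CAlg_{\O(V)}}(\H'(V),\O(V)^\wedge_I).\]
By Proposition~\ref{pr:etale} and Lemma~\ref{lm:lift}, this is the set of compatible sections of the covers $\Spec W_m$ over the reduction of $C^\heartsuit$ modulo $I$. The target of the restriction map is the set of compatible sections along $e$.

Regard $\Spec W_m$ as an \'etale sheaf $Y$ on this reduction. By proper base change, the stalk of $f_*Y\to e^*Y$ at a geometric point is evaluation at $e$ on the sections of $Y$ over the fibre. The fibre is connected and $Y$ splits completely over it, so this is a bijection. Hence $f_*Y\cong e^*Y$, which proves (2).
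\end{proof}

\section{Abel's theorem for oriented curves}\label{sec:proof}

We first pass from the sphere $S^2$ to the Quillen formal group.

\begin{lemma}\label{lm:periodic}
Under the hypothesis on $A$ in Proposition~\ref{pr:double}, the restriction map $\Map_*(\CP,C(R))\to\Omega^2_eC(R)$ is an equivalence, and $A$ is complex-periodic.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:double}(1), $\pi_i(C(R),e)=0$ for $i\geq3$, which gives the first claim. In particular $\eta$ extends over $\CP$. The extension factors through the formal completion $\widehat C$, as $\CP$ is connected. So we get maps of augmented algebras $\O_{\widehat C}\to A^{\CP}\to A^{S^2}$. On $\pi_0$ of augmentation ideals, the composite is the projection to $\pi_0e^*\omega$ followed by the Bott map, so it is surjective. Thus $\widetilde A^0(\CP)\to\widetilde A^0(S^2)$ is surjective. By weak periodicity the same holds in degree $2$, so $A$ is complex-orientable. (This is the argument of \cite[Pr.4.3.23]{ec2}.)
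\end{proof}

For complex-periodic $A$, let $Q=\Spf A^{\CP}$ be the Quillen formal group of \cite[\S4.1]{ec2}. It is a formal group over $R$ whose coalgebra $\mathcal C=\tau_{\geq0}(A\otimes\Sigma^\infty_+\CP)$ is a projective $R$-module. There is a tautological $\Z$-linear map $\CP\to Q(R)$, and the Bott map of its restriction to $S^2$ is an equivalence.

\begin{lemma}\label{lm:affinise}
Let $A$ be complex-periodic, let $X$ be a flat $R$-scheme and let $Y$ be any spectral $R$-scheme. For all $a\geq0$, restriction along $\CP\to Q(R)$ is an equivalence
\[\Map_R(Q^a\times X,Y)\xrightarrow{\ \simeq\ }\Map\big((\CP)^a,\Map_R(X,Y)\big).\]
\end{lemma}

\begin{proof}
Both sides are Zariski sheaves in $X$, and both map to $\Map_R(X,Y)$ by restriction to the base point. Compare the fibres over a map $h\colon X\to Y$. We may assume that $X=\Spec B$ and that $h$ lands in an affine open $\Spec T$ of $Y$. Every point of either fibre then factors through $\Spec T$, because $Q^a$ is infinitesimal and $(\CP)^a$ is connected. So we may assume that $Y=\Spec T$.

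Put $B_A=B\otimes_RA$, so that $\tau_{\geq0}B_A=B$ by flatness. As $\mathcal C$ is projective,
\[\Gamma(Q^a\times X,\O)=\map_R(\mathcal C^{\otimes a},B)=\tau_{\geq0}\map_R(\mathcal C^{\otimes a},B_A)=\tau_{\geq0}\big(B_A^{(\CP)^a}\big).\]
Since $T$ is connective, the space of algebra maps from $T$ to this ring is the space of maps from $(\CP)^a$ to $\Map(T,B_A)=\Map(T,B)$.
\end{proof}

\begin{prop}\label{pr:complete}
Let $C$ be a pointed curve of genus one over a $p$-local ring $A$, with an orientation $\eta$. Suppose that $C^\heartsuit$ has a Weierstrass equation and that $A$ is complete with respect to $I=(p,v)$. Then $\Law(C)$ is contractible.
\end{prop}

\begin{proof}
By Lemma~\ref{lm:periodic}, $A$ is complex-periodic, so we may take $G=Q$ in \S\ref{sec:def}. Let $X^\law$ and $X^\act$ be the fibres of $\M^\law(R)$ and $\M^\act(R)$ over $C\in\M_{1,1}(R)$. There are maps
\[X^\law\xrightarrow{\ u\ }X^\act\xrightarrow{\ o\ }\Omega^2_eC(R),\]
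where $o$ restricts the orbit map $Q\to C$ of $e$ along $S^2\to Q(R)$.

For any group law on $C$, Lemma~\ref{lm:affinise} with $X=\Spec R$, together with (\ref{eq:end}), gives
\[\Map_\Z(Q,C)\simeq\Map_\Z(\Sigma^2\Z,C(R))\simeq\Omega^2_eC(R).\]
So the fibre of $o\circ u$ over $\eta$ is $\Law(C)$.

Next, Lemma~\ref{lm:affinise} with $X=Y=C$, together with (\ref{eq:end}) for monoids, identifies actions of $Q$ on $C$ with actions of $\CP$. That is,
\[X^\act\simeq\Map_*\big(K(\Z,3),\mathrm B\!\Aut_R(C)\big).\]
By Proposition~\ref{pr:double}, the space $\Omega^3\mathrm B\!\Aut_R(C)=\Omega^2_\id\Map_R(C,C)$ is discrete. So $\mathrm B\!\Aut_R(C)$ is $3$-truncated, and restriction to $S^3\subseteq K(\Z,3)$ identifies $X^\act$ with $\Omega^2_\id\Map_R(C,C)$. Under this identification $o$ is evaluation at $e$, which is an equivalence by Proposition~\ref{pr:double}(2).

Hence there is an essentially unique action $\zeta$ with $o(\zeta)=\eta$, and $\Law(C)$ is the fibre of $u$ over $\zeta$. The orbit map of $\zeta$ carries the orientation of $Q$ to $\eta$. Both Bott maps are equivalences, so the orbit map is an isomorphism on cotangent lines. By Lemma~\ref{lm:cohesive}, the reduction of $\zeta$ to $\pi_0R$ is therefore a pair $(E,\phi)$ in which $\phi$ is an isomorphism onto $\widehat E$.

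Each $\pi_nR$ is $I$-complete. By Corollary~\ref{cor:support}(2) and Lemma~\ref{lm:obstruction}, the hypothesis of Proposition~\ref{pr:postnikov}(2) holds. So the fibre of $u$ over $\zeta$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $R=\tau_{\geq0}A$ and $A'=A\otimes_R\G_C$. For any $A$-algebra $B$ we have
\[\Map_{\CAlg_A}(A',B)\simeq\Map_{\CAlg_R}(\G_C,\tau_{\geq0}B)\simeq\Law(C_B).\]
So it suffices to show that the cofibre $Z$ of $A\to A'$ vanishes. We may check this Zariski locally and after localising at a prime $p$. So assume that $A$ is $p$-local and that $C^\heartsuit$ has a Weierstrass equation, and put $I=(p,v)$.

The curve has no supersingular fibres over $R[1/p]$ or over $R[1/v]$. By Theorem~\ref{thm:B}, $Z[1/p]=Z[1/v]=0$.

If $B$ is an $I$-complete $A$-algebra, then $C_B$ is oriented, so $\Law(C_B)$ is contractible by Proposition~\ref{pr:complete}. Thus $A^\wedge_I$ and $(A')^\wedge_I$ corepresent the same functor on $I$-complete $A$-algebras, and $Z^\wedge_I=0$. Together these three statements give $Z=0$.
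\end{proof}

\section{Topological modular forms and Weierstrass algebras}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The fibre of $\M_\Ell^\ori(A)\to\M_{1,1}^\ori(A)$ over $(C,\eta)$ is $\Law(C)$, which is contractible by Theorem~\ref{thm:A}. Lurie shows that $\TMF\simeq\Gamma(\M_\Ell^\ori,\O)$, and that the base of an oriented elliptic curve is complex-periodic \cite[\S7 \& Pr.4.3.23]{ec2}. Finally, if $A$ is complex-periodic and its formal group has height at most a fixed integer at all primes, then $\M^\ori_\Ell(A)\simeq\Map_{\CAlg}(\TMF,A)$. This is a theorem of Balderrama, Davies and Linskens, in the form stated in \cite[\S5]{DL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Fix a pointed curve $C$ of genus one. By Lemma~\ref{lm:affinise}, pointed maps $Q\to C$ are the same as pointed maps $\CP\to C(R)$. Such a map is an equivalence onto $\widehat C$ exactly when it is an isomorphism on cotangent lines, that is, when its restriction to $S^2$ is an orientation. If $C$ admits an orientation, then this restriction is an equivalence of mapping spaces, by Lemma~\ref{lm:periodic} with $I=(p)$. So the space in (2) is $\M_{1,1}^\ori(A)$, and Corollary~\ref{cor:C} identifies it with the space in (1).

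A curve as in (2) gives the Weierstrass algebra $J=\Gamma(C_A\smallsetminus e,\O)$, which maps to the localisation $A^{t\TT}$ of $A^{h\TT}=A^{\CP}$. Conversely, let $J$ be a Weierstrass algebra. The classical curve $E$ is canonically recovered as $\mathrm{Proj}$ of the Rees algebra of $\pi_0J$, filtered by order of pole. For an affine open $V\subseteq E$, let $J_V$ be the Zariski localisation of $J$ corresponding to $V\smallsetminus e$, and let $A_V$ be the Zariski localisation of $A$ corresponding to $e^{-1}V$. The map $J\to A^{t\TT}\to A_V^{t\TT}$ factors uniquely through $J_V$, because it does so on $\pi_0$. Define
\begin{equation}\label{eq:glue}
\O(V)=J_V\times_{A_V^{t\TT}}A_V^{h\TT}.
\end{equation}
This is a Zariski sheaf on $E$.

For $V$ small enough choose a coordinate $z$ at $e$. For any $\pi_0A$-module $M$, put $M_V=M\otimes_{\pi_0A}\pi_0A_V$. The sequence
\[0\to M\otimes\O_E(V)\to\big(M\otimes\O_E(V\smallsetminus e)\big)\oplus M_V[[z]]\to M_V((z))\to0\]
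is exact, because $\O_E(V\smallsetminus e)/\O_E(V)$ is the free $\pi_0A_V$-module of principal parts. Taking $M=\pi_iA$ shows that $\pi_i\O(V)=\pi_iA\otimes\O_E(V)$. So (\ref{eq:glue}) defines a flat lift of $E$, whose completion at $e$ is identified with $\Spf A^{h\TT}$ and whose functions away from $e$ are $J$. The same exact sequence shows that the structure sheaf of any curve as in (2) is the pullback (\ref{eq:glue}). The two constructions are therefore mutually inverse.
\end{proof}

\begin{remark}[The Tate curve]
The Tate curve over $\Z((q))$ has Hasse invariant $1$ at every prime. By Theorem~\ref{thm:B}, every flat lift of it as a pointed curve, over any $\E_\infty$-ring whose $\pi_0$ is $\Z((q))$, has an essentially unique group law. In particular, the derived Tate curve of \cite[Th.A]{DL} is determined by its underlying pointed scheme and its orientation. To construct it, or to compare two constructions of it, one need only deal with these.
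\end{remark}

\begin{remark}[Genus zero]
The hypothesis on the genus in Theorem~\ref{thm:E} cannot be weakened to $g\neq1$. Glue two copies of $\Spec\KU[q]$ along $\mathbf G_m$ and mark the point $q=1$. The orientation of $\mathbf G_m$ over $\KU$ from \cite[\S6.5]{ec2} makes this projective line an oriented curve, and it has no group law.
\end{remark}

\end{document}
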